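\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\MM}{\mathbf M}
\newcommand{\mm}{\mathfrak m}
\newcommand{\bd}{\partial}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\str}{str}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

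\title[From disk potentials to geography]{From disk potentials to the geography\\ of symplectic Fano six-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We use mirror symmetry to bound the degree of closed monotone symplectic six-manifolds. Suppose such a manifold contains a monotone Lagrangian torus whose disk potential has the origin in the interior of its Newton polytope, as one expects of an SYZ fibre. We prove that $c_1^3\le 72$, and that the form $\int c_1ab$ on the second cohomology has one positive and at most 18 negative squares. No complex structure, divisor or group action is assumed.

On the way we show, in every dimension, that the fibres of such a potential have geometric genus one and maximally unipotent monodromy at infinity.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Overview}
A closed symplectic manifold with $[\omega]=c_1$ is called \emph{monotone}, or \emph{symplectic Fano}. Complex Fano manifolds of a given dimension have bounded degree \cite{KMM}, and it is a basic question whether this has a symplectic explanation. In real dimension four every monotone manifold is a del Pezzo surface. In dimensions twelve and higher the degree is unbounded, by examples of Fine and Panov \cite{FP}. In dimension six, the bounds that we know in the literature all require a Hamiltonian group action.

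Tonkonog \cite{T1} related the disk potential of a monotone Lagrangian torus to closed-string invariants, in support of the view that the potential is a chart of the mirror. We use this chart to constrain the ambient manifold. Even when that manifold is not known to be algebraic, the potential is a Laurent polynomial, so Hodge theory applies to its fibres. In dimension six the outcome is the inequality
$$c_1^3\le 72.$$

\subsection{Mirror symmetry context}
The mirror of a Fano manifold $X$ of complex dimension $n$ should be a proper function with Calabi--Yau fibres, which degenerate maximally at infinity. An SYZ fibre $L$ should give a chart $(\C^*)^n$ on which this function is the potential of $L$ \cite{Au,T1}. Lefschetz thimbles should correspond to sheaves on $X$, the compact torus in the chart to a point, and the monodromy at infinity to tensoring with the anticanonical bundle.

We prove the homological part of this dictionary for every monotone torus in every monotone manifold. It turns $c_1^n$ into the size of the monodromy at infinity. For $n=3$ the fibres carry Hodge structures of K3 type, and an automorphic form bounds that size, just as the modular discriminant bounds the index $k$ of a fibre $I_k$ in a rational elliptic surface.

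\subsection{Main results}
Let $X$ be a closed connected monotone manifold of dimension $2n\ge4$, and write $c_1^n$ for its degree. Let $L\subset X$ be a Lagrangian torus with a fixed orientation and spin structure. We assume it is monotone, that is, $\omega=\mu/2$ on $H_2(X,L)$. Put $\Lambda=H_1(L;\Z)$ and $T=\mathrm{Hom}(\Lambda,\C^*)$. The potential $W\in\Z[\Lambda]$ counts Maslov index 2 disks through a point of $L$, and is a function on $T$.

We call $L$ \emph{complete} if the origin is an interior point of the Newton polytope of $W$. Monotone toric fibres are complete, and so are the tori arising from $\Q$-Gorenstein toric degenerations of Fano manifolds \cite{GM}. We make no non-degeneracy assumption on $W$.

\begin{theorem}\label{th:main}
Let $X$ be a closed monotone symplectic six-manifold which contains a complete monotone Lagrangian torus.
\begin{enumerate}
\item[(i)] One has $c_1^3\le72$.
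\item[(ii)] The form $(a,b)\mapsto\int_Xc_1ab$ on $H^2(X;\R)$ has exactly one positive square and at most $18$ negative squares. In particular, $b_2(X)\le19$ if multiplication by $c_1$ is injective on $H^2(X;\R)$.
\item[(iii)] If $b_2(X)=1$, then $c_1^3$ is an even divisor of one of the numbers
$$22,\ 28,\ 30,\ 40,\ 48,\ 50,\ 54,\ 64,\ 72.$$
\end{enumerate}
\end{theorem}

Recall that $c_1^3$ is even, because $c_1c_2/24$ and $c_1^3/2+c_1c_2/8$ are indices of Dirac operators. Since disks lift to covers, a connected finite cover of $X$ again contains a complete torus. This gives the following.

\begin{corollary}
In Theorem~\ref{th:main}, every subgroup of finite index in $\pi_1(X)$ has index at most $36$. In particular $b_1(X)=0$.\qed
\end{corollary}

\begin{remark}
We do not know whether every monotone six-manifold contains a complete torus, so the general boundedness question remains open. We also do not reach the sharp bound $64$ for smooth Fano threefolds. The number $72$ is the sharp bound for Fano threefolds with Gorenstein canonical singularities \cite{Pr}.
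\end{remark}

Completeness can sometimes be read off from quantum cohomology.

\begin{proposition}\label{prop:simple}
If quantum multiplication by $c_1$ on $H^{\mathrm{ev}}(X;\C)$ has simple spectrum, then every monotone torus in $X$ is complete.
\end{proposition}

The remaining statements hold in all dimensions. Let $V$ be a very general fibre of $W$, and $\overline V$ a smooth projective compactification. The \emph{transcendental part} $\E\subset H^{n-1}(\overline V;\Q)=H_{n-1}(\overline V;\Q)$ is the smallest rational Hodge substructure containing $H^{n-1,0}$.

\begin{theorem}\label{th:fibres}
Suppose $L$ is complete. Then $\overline V$ is connected and has geometric genus one. The monodromy $M$ around $W=\infty$ satisfies $(M-1)^n=0$ on $\E$. There is an integral class $\gamma\in H_{n-1}(V)$, not orthogonal to $\E$, such that
$$(M-1)^{n-1}y\cdot y'=\pm\, c_1^n\,(y\cdot\gamma)(y'\cdot\gamma)\qquad\text{for all }y,y'\in\E.$$
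\end{theorem}

All the Floer theory is contained in the next theorem. For $t\in\C^*$ consider the spaces of rapid decay cycles
$$H^\pm_t=H_n\bigl(T,\{\pm\Re\, tW\ll0\};\C\bigr),\qquad H^\pm=H^\pm_1.$$
There is an intersection pairing between $H^+$ and $H^-$. Turning $t$ once around the origin gives an automorphism $\MM$ of $H^+$. The compact torus $T_c\subset T$ has a class in both spaces.

\begin{theorem}\label{th:ch}
For every monotone torus $L$ there are linear maps $\ch^\pm\colon H^\pm\to H^{\mathrm{ev}}(X;\C)$ such that
\begin{enumerate}
\item[(a)] $\ch^+(\MM\Gamma)=e^{2\pi i c_1}\ch^+(\Gamma)$;
\item[(b)] $\int_X\ch^+(\Gamma)\,\ch^-(\Gamma')=\pm(2\pi i)^n\,\Gamma\cdot\Gamma'$, with a sign independent of $\Gamma,\Gamma'$;
\item[(c)] $\ch^+(T_c)$ and $\ch^-(T_c)$ both equal $(2\pi i)^n\,\pt$ up to sign.
\end{enumerate}
\end{theorem}

\subsection{Proof idea}
To a parametrised holomorphic disk we assign the mean value of its boundary loop, a point of $L$. When a disk bubble forms, the mean value remembers only its position and its homology class. As a result, disks with a constraint at the centre define classes in the twisted de Rham cohomology of $W$. A second marked point shows that these classes obey the quantum differential equation, and annuli compute their pairing. This is Theorem~\ref{th:ch}.

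It follows that the monodromy at infinity is unipotent. A second holomorphic form on the fibres would then grow too fast, which proves Theorem~\ref{th:fibres}. For $n=3$, Noether's formula bounds the rank of $\E$, so its lattice embeds in $\II_{2,26}$. We choose the embedding so that Borcherds' form gives a cusp form with a high order of vanishing, and evaluate it on the periods of the fibres.

\subsection*{Structure of the paper}
Section~\ref{sec:fibres} deduces Theorem~\ref{th:fibres} from Theorem~\ref{th:ch}, and Section~\ref{sec:geo} deduces Theorem~\ref{th:main}(i),(iii). Section~\ref{sec:prep} prepares for the proof of Theorem~\ref{th:ch}, which is given in Section~\ref{sec:proof}. Section~\ref{sec:var} contains the proofs of Theorem~\ref{th:main}(ii) and Proposition~\ref{prop:simple}.

\subsection*{Related work}
For monotone manifolds with Hamiltonian symmetry, see Lindsay and Panov \cite{LP}, Charton and Kessler \cite{CK}, and the volume bounds of Konstantis, Sabatini and Zoller \cite{KSZ}. Golyshev \cite{Go} recovered the numerical classification of Fano threefolds of Picard rank one from a modularity hypothesis. Part (iii) of Theorem~\ref{th:main} follows his idea, with modularity supplied by the torus.

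Theorem~\ref{th:ch} extends to all rapid decay cycles the picture behind Tonkonog's theorem \cite{T2} on periods over $T_c$. It is modelled on the compatibility of open-closed maps with connections and pairings \cite{GPS,GS,Hu,PS}. The annulus argument is a Cardy relation, as in \cite{Ab}, and the use of boundary loops goes back to Fukaya \cite{Fu}. We give a direct proof because we need an identity of algebraic forms on all of $T$, where $W$ may have no critical points. For isolated critical points, see Smith \cite{Sm}. Adaloglou and Hauber \cite{AH} use periods to control the Newton polygon in their classification of monotone tori in $\C P^2$. The use of Borcherds' form to constrain families of K3 surfaces is due to \cite{BKPS}, and Lemma~\ref{lem:cusp} quantifies the cuspidality argument of \cite{GHS}.

\section{The fibres of the potential}\label{sec:fibres}

In this section $L$ is complete, and we assume Theorem~\ref{th:ch}. Write $V_w=W^{-1}(w)$ and $\Omega=d\log x_1\wedge\dots\wedge d\log x_n$, and let $\theta_w=\Omega/dW$ be the induced form on $V_w$.

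\subsection{Monodromy at infinity}
Choose $R$ so that $W$ is a locally trivial fibration over $\{|w|\ge R\}$. Then $H^+=H_n(T,V_{-R})$ and $H^-=H_n(T,V_R)$. The images of the boundary maps $\bd$ are the spaces
$$H^{\mathrm{van}}=\ker\bigl(H_{n-1}(V)\to H_{n-1}(T)\bigr).$$
Transport clockwise around $|w|=R$ defines $M$, and the first half of this turn identifies $V_{-R}$ with $V_R$. The trace of a cycle $y$ under the full turn is a class $\tau y\in H^+$. From the definitions,
$$\MM=1+\tau\bd,\qquad \bd\tau=M-1,\qquad \tau y\cdot\Gamma'=\pm\,y\cdot\bd\Gamma'.$$
Together with Theorem~\ref{th:ch}, this gives for $k\ge0$
\begin{equation}\label{eq:pair}
(M-1)^k\bd\Gamma\cdot\bd\Gamma'=\pm(2\pi i)^{-n}\int_X(e^{2\pi ic_1}-1)^{k+1}\,\ch^+(\Gamma)\,\ch^-(\Gamma').
\end{equation}

Take a vertex $v$ of the Newton polytope, and translate $T_c$ along a real one-parameter subgroup on which $x^v$ becomes the dominant monomial. Stop each point when $|W|=R$. For large $R$ the result is a torus fibred by $W$ over the circle. Let $\gamma$ be the class of a fibre, so that $M\gamma=\gamma$ and $\tau\gamma=\pm T_c$. A parallel choice of the starting torus gives a disjoint fibre, so $\gamma\cdot\gamma=0$.

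By parts (b) and (c) of Theorem~\ref{th:ch}, the $H^0$-component of $\ch^+(\Gamma)$ is $\pm\Gamma\cdot T_c=\pm\bd\Gamma\cdot\gamma$, and likewise for $\ch^-$. Hence for $y,y'\in H^{\mathrm{van}}$,
\begin{equation}\label{eq:van}
(M-1)^ny\cdot y'=0,\qquad (M-1)^{n-1}y\cdot y'=\pm\,c_1^n\,(y\cdot\gamma)(y'\cdot\gamma).
\end{equation}

The period $\int_\gamma\theta_w$ is meromorphic at infinity, by regularity of the Gauss--Manin connection. Its integral against $dw$ over $|w|=R$ is $\pm\int_{T_c}\Omega\ne0$. So there is $c>0$ with
\begin{equation}\label{eq:period}
\Bigl|\int_\gamma\theta_w\Bigr|\ge c/|w|\qquad\text{for large }|w|.
\end{equation}

\subsection{The geometric genus}
Let $Y$ be a smooth projective compactification of $T$ which dominates a smooth projective toric one, and on which $W$ extends to a morphism $Y\to\mathbb P^1$. Denote its fibres by $\overline V_w$. The form $\Omega$ has poles only along divisors given by monomial valuations. By completeness, $W$ has a pole along each of them. So $\Omega$ is holomorphic on $Y\setminus\overline V_\infty$, and $\theta_w$ is holomorphic on each smooth fibre $\overline V_w$ with $w\in\C$.

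\begin{proof}[Proof of Theorem~\ref{th:fibres}]
The kernel of the restriction $H^{n-1}(\overline V)\to H^{n-1}(\overline V\setminus V)$ is a Hodge substructure containing $H^{n-1,0}$. Thus every class in $\E$ is represented by a cycle in $V$. The operator $M-1$ maps $H_{n-1}(V)$ to $H^{\mathrm{van}}$, and $M$ is an isometry of the non-degenerate space $\E$. By \eqref{eq:van}, $M$ is unipotent on $\E$.

Take a holomorphic top form on a general fibre $\overline V_{w_0}$. Since $H^1(Y,K_Y)=0$, it is the residue of a section of $K_Y(\overline V_{w_0})$. This section can be written as $g\Omega/(W-w_0)$ for a Laurent polynomial $g$. We claim that $g$ is constant.

The form $g\theta_w$ is holomorphic on each smooth finite fibre, so its class lies in $\E_\C$. Put $N=\log M$. Near infinity this class is $\exp(\pm N\log w/2\pi i)\,\xi(w)$, with $\xi$ meromorphic. By the Hodge--Riemann relations, the average of the squared $L^2$-norm $\|g\theta_w\|^2$ over the circle $|w|=r$ is a convergent series
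\begin{equation}\label{eq:series}
\sum_{k\le k_0}r^{2k}P_k(\log r),
\end{equation}
where the $P_k$ are polynomials of bounded degree. The form $g\Omega/(W-w_0)$ is holomorphic near $\overline V_\infty$, hence square integrable there. So \eqref{eq:series} is integrable against $dr/r$, which forces $P_k=0$ for $k\ge0$. By Fubini's theorem,
$$\int_{|W|\le r}|g|^2\,|\Omega\wedge\overline\Omega|$$
grows at most like a power of $\log r$. On the other hand, the set $\{|W|\le r\}$ contains all $x$ for which $(\log|x_1|,\dots,\log|x_n|)$ lies in a ball of radius $c\log r$ about the origin. If $g$ had a non-constant monomial, Parseval's identity on the compact tori would make the integral grow at least like a positive power of $r$. This proves the claim. So $\theta$ spans $H^{n-1,0}(\overline V)$. As it is non-zero on every component, $\overline V$ is connected.

It follows that $\E$ is an irreducible Hodge structure. By the theorem of the fixed part \cite{Sch}, the invariants of the full monodromy group in $\E$ are either zero or everything. In the latter case there are no logarithms in \eqref{eq:series}, and the volume of $\{|W|\le r\}$ is $O(\log r)$. But it is at least a multiple of $(\log r)^n$. So there are no invariants, and dually no coinvariants. Hence $\E$ is spanned by differences of cycles related by monodromy, which lie in $H^{\mathrm{van}}$. Now \eqref{eq:van} applies to $\E$. Finally, $\gamma$ is not orthogonal to $\E$ by \eqref{eq:period}.
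\end{proof}

\section{Automorphic forms and the degree of six-manifolds}\label{sec:geo}

In this section $n=3$ and $L$ is complete.

\subsection{The transcendental lattice}
Let $E$ be the lattice of integral classes in $\E$, and $G\subset O(E)$ the monodromy group. We denote the intersection form by $(\ ,\ )$ and put $N=\log M$.

\begin{lemma}\label{lem:lattice}
The lattice $E$ is even, of signature $(2,\rho)$ with $1\le\rho\le19$. It contains the isotropic vector $\gamma\ne0$, and
$$Ny=(y,\gamma)h-(y,h)\gamma$$
for a rational vector $h\perp\gamma$ with $(h,h)=c_1^3$. If $b_2(X)=1$, then $\rho=1$.
\end{lemma}

\begin{proof}
Since $p_g=1$, the lattice $E$ is the orthogonal complement of the N\'eron--Severi group, and has two positive squares. It is orthogonal to the canonical class, hence even. It is a birational invariant. A minimal model of $\overline V$ has $K^2\ge0$, so Noether's formula gives $b_2=22-8q-K^2\le22$ for it. Thus $\rho\le19$.

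Write $\gamma=\gamma_E+\gamma_{NS}$. By Theorem~\ref{th:fibres}, $N^2y=\pm c_1^3(y,\gamma)\gamma_E$ and $N^3=0$, so $\gamma_E$ is isotropic. Since $\gamma$ is isotropic, so is $\gamma_{NS}$. The surface $V$ is affine, and a suitable $\overline V$ has a big and nef divisor supported outside $V$. The class $\gamma_{NS}$ is orthogonal to it, and vanishes by the Hodge index theorem.

Since $N^2\ne0$, the degeneration has type III. Its weight filtration is $\Q\gamma\subset\gamma^\perp\subset\E$, so the skew operator $N$ has the stated form, and $(h,h)>0$ by the nilpotent orbit theorem \cite{Sch}. In particular $\rho\ge1$. Now $N^2y=-(h,h)(y,\gamma)\gamma$ gives $(h,h)=c_1^3$.

By \eqref{eq:pair} with $k=0$, the rank of $E$ is at most the rank of multiplication by $c_1$ on $H^{\mathrm{ev}}(X)$. This is $3$ when $b_2(X)=1$.
\end{proof}

\begin{lemma}\label{lem:below}
Near each $w_0\in\C$, the norm $\|\theta_w\|$ is bounded away from zero.
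\end{lemma}

\begin{proof}
The polynomial $W-w_0$ is not a monomial, so it has a zero in $T$. Near a smooth point of its reduced zero set there are coordinates with $W-w_0=z_1^e$. There $\theta_w$ is a unit times $z_1^{1-e}dz_2\wedge dz_3$, and this chart alone gives the bound.
\end{proof}

\subsection{A cusp form}
Let $\II=\II_{2,26}$ be the even unimodular lattice of signature $(2,26)$. A \emph{root} is a vector of square $-2$. Automorphic forms of weight $k$ are viewed as functions of degree $-k$ on a component of the cone $\{(Z,Z)=0,\ (Z,\overline Z)>0\}$. A primitive isotropic vector $\gamma_0$ identifies the slice $(Z,\gamma_0)=1$ with a tube domain in $(\gamma_0^\perp/\gamma_0)\otimes\C$, with coordinate $z$.

We use the following theorem of Borcherds \cite{Bo}, see also \cite{BKPS}. There is a form $\Phi_{12}$ of weight $12$ and character $\det$ for $O^+(\II)$, whose divisor is the sum of the hyperplanes orthogonal to roots, each with multiplicity one. Its Fourier expansion $\sum c(l)e^{2\pi i(l,z)}$ involves only isotropic vectors $l\in\gamma_0^\perp/\gamma_0$ in the closed positive cone.

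\begin{lemma}\label{lem:embed}
There is an embedding $E\subset\II$, not necessarily primitive, whose orthogonal complement contains the root system $D_{23-\rho}$.
\end{lemma}

\begin{proof}
Over $\Q_p$, a non-degenerate quadratic space embeds in any other whose dimension is greater by three. By the Hasse--Minkowski theorem, $E_\Q$ embeds in $\langle1\rangle^2\oplus\langle-1\rangle^{\rho+3}$. So $E\oplus D_{23-\rho}(-1)$ is an even lattice in $\langle1\rangle^2\oplus\langle-1\rangle^{26}\cong\II_\Q$. It lies in a maximal even lattice of full rank. All such lattices are locally isometric, so this one is unimodular, hence isomorphic to $\II$. For these facts see \cite[\S\S63, 66, 82, 91]{OM}.
\end{proof}

Fix such an embedding. Let $K=E^\perp$, a negative definite lattice of rank $26-\rho$. Let $\Delta$ be its root system, $\varrho$ the half-sum of its positive roots, and $|\varrho|^2=-(\varrho,\varrho)$. The \emph{quasi-pullback}
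$$\Psi=\Bigl(\Phi_{12}(Z)\Big/\prod_{r\in\Delta^+}(r,Z)\Bigr)\Big|_{E\otimes\C}$$
is holomorphic of weight $k=12+|\Delta^+|$. It vanishes only at points orthogonal to a non-zero vector of $E_\Q$. Let $G_0\subset G$ be the subgroup of finite index acting trivially on $E^\vee/E$. Its elements extend to $\II$ by the identity on $K$, so $|\Psi|$ is $G_0$-invariant.

\begin{lemma}\label{lem:cusp}
At every isotropic line of $E_\Q$, the Fourier exponents of $\Psi$ lie in the positive cone and have square at least $|\varrho|^2$.
\end{lemma}

\begin{proof}
In tube coordinates the factors $(r,Z)$ are affine functions. So $\Psi$ is a non-zero multiple of the restriction of $\bigl(\prod_{r\in\Delta^+}\bd_r\bigr)\Phi_{12}$. An exponent $l=l_E+l_K$ survives this differentiation only if $(l,r)\ne0$ for all $r\in\Delta$. The projection of $l_K$ to the span of $\Delta$ is then a regular integral weight. It is conjugate under the Weyl group to $\varrho$ plus a dominant weight, and so has length at least $|\varrho|$. Since $l$ is isotropic, $(l_E,l_E)=-(l_K,l_K)\ge|\varrho|^2$.
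\end{proof}

In particular $\Psi$ is a cusp form, so its Petersson norm $|\Psi(Z)|\,(Z,\overline Z)^{k/2}$ is bounded.

\subsection{The degree is at most 72}

\begin{proposition}\label{prop:bound}
One has $c_1^3\le(12+|\Delta^+|)^2/|\varrho|^2$.
\end{proposition}

\begin{proof}
The function
$$u(w)=\sum_{g\in G_0\backslash G}\log|\Psi(g\theta_w)|$$
is single-valued and subharmonic outside a finite subset of $\C$. It is not identically $-\infty$, because a very general $\theta_w$ is orthogonal to no non-zero vector of $E_\Q$. By Lemma~\ref{lem:below} and the bound on the Petersson norm, $u$ is locally bounded above. So it extends to a subharmonic function on $\C$.

Write $\gamma=m\gamma_0$ with $m\ge1$ and $\gamma_0$ primitive in $\II$. By the nilpotent orbit theorem, the tube coordinate of $\theta_w/(\theta_w,\gamma_0)$ satisfies
$$\Im z=\frac{\log|w|}{2\pi}\,mh+O(1)\qquad\text{as }w\to\infty,$$
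where the sign of $h$ is chosen to put it in the positive cone. Lemma~\ref{lem:cusp} and the reverse Cauchy--Schwarz inequality give $(l_E,mh)\ge|\varrho|\sqrt{c_1^3}$ for each exponent $l_E$. Using homogeneity and \eqref{eq:period}, we get
$$\log|\Psi(\theta_w)|\le\Bigl(k-|\varrho|\sqrt{c_1^3}\Bigr)\log|w|+O(1).$$
The same argument applies to $g\theta_w$ at the isotropic vector $g\gamma$. If the coefficient were negative, $u$ would tend to $-\infty$ at infinity, contradicting the maximum principle.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}(i)]
Since $23-\rho\ge4$, the system $D_{23-\rho}$ lies in an irreducible component $\Delta_0\subset\Delta$ of type $D$ or $E$. The other components have total rank at most $3$, hence at most $6$ positive roots, and they only increase $|\varrho|$. The data for $\Delta_0$ are:
$$
\begin{array}{c|cccc}
 &D_j&E_6&E_7&E_8\\ \hline
|\Delta_0^+|&j(j-1)&36&63&120\\
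|\varrho_0|^2&j(j-1)(2j-1)/6&78&399/2&620
\end{array}
$$
In type $E$, Proposition~\ref{prop:bound} gives $c_1^3<38$. In type $D_j$ it gives
$$c_1^3\le\frac{6\,(j(j-1)+18)^2}{j(j-1)(2j-1)}<3j-\frac32+\frac{216}{2j-1}+\frac{1944}{j(j-1)(2j-1)}.$$
The right side is convex in $j$, and is less than $73$ for $j=4$ and $j=23$. This settles $4\le j\le23$.

Recall that $K$ has rank at most $25$. If $j=24$ there is at most one further positive root, so $c_1^3\le565^2/4324<74$. This suffices because $c_1^3$ is even. If $j=25$, then $c_1^3\le612^2/4900<77$. In this case $K_\Q\cong\langle-1\rangle^{25}$, and Witt cancellation shows that $\gamma^\perp/\gamma\cong\langle1\rangle$ in $E_\Q$. So $c_1^3=(h,h)$ is a square, and is at most $64$.
\end{proof}

\subsection{The case $b_2=1$}

\begin{proof}[Proof of Theorem~\ref{th:main}(iii)]
Here $E$ has rank $3$. The monodromy representation is semisimple and $N$ is a single Jordan block, so the representation is irreducible. The orbit $G\gamma$ therefore spans a lattice of rank $3$. Divide its form by the greatest common divisor $d$ of the numbers $(\gamma,g\gamma)$. The result is even, since it is spanned by isotropic vectors, and contains a vector whose product with $\gamma$ is $1$. So it is $U\oplus\langle2\nu\rangle$ for some $\nu\ge1$, with $\gamma$ in the hyperbolic plane $U$.

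The period domain of this lattice is the upper half-plane, with coordinate $z$. The isometries preserving it act through the extension of $\Gamma_0(\nu)$ by all Atkin--Lehner involutions \cite{Do,Ka}. The quotient has hyperbolic area $\frac\pi3\psi(\nu)$, where
$$\psi(\nu)=\prod_{p^e\|\nu}\tfrac12\,p^{e-1}(p+1).$$
The monodromy at infinity is $z\mapsto z\pm\ell$ for an integer $\ell\ge1$. Comparing the two expressions for $N^2$ gives $d\,c_1^3=2\nu\ell^2$. The period map from $\mathbb P^1$ to the compactified quotient has degree at least $\ell$.

The norm $\|\theta_w\|$ is a constant multiple of $|(\theta_w,\gamma)|\Im z$. So the Laplacian of $-\log\|\theta_w\|$ is the pullback of the hyperbolic area form. By Lemma~\ref{lem:below} and \eqref{eq:period}, this function is subharmonic on $\C$ and at most $\log|w|+O(1)$ at infinity. Its Laplacian thus has total mass at most $2\pi$, which gives $\ell\,\psi(\nu)\le6$. The possibilities are:
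$$
\begin{array}{c|ccccc}
\nu&1&2&3&4,5,6&7,8,9,10,11,12,14,15\\ \hline
\ell\le&6&4&3&2&1
\end{array}
$$
In each case $2\nu\ell^2$ divides a number in the statement.
\end{proof}

\section{Preparations}\label{sec:prep}

From now on $L$ is any monotone torus. We identify it with $\Lambda_\R/\Lambda$.

\subsection{The superpotential}
For $B\in H_2(X,L)$ of Maslov index $2$, let $n_B$ be the degree of the evaluation map on holomorphic disks in class $B$ with one boundary marked point. Then $W=\sum n_Bx^{\bd B}$. It is independent of the almost complex structure and invariant under Hamiltonian isotopy.

The algebraic forms on $T$ are $\Omega^*=\C[\Lambda]\otimes\bigwedge^*\Lambda$, where $v\in\Lambda$ stands for $d\log x^v$. For a Laurent polynomial $F$, let $\mathcal H(F)$ be the cohomology of $(\Omega^*[t],\,d+t\,dF\wedge)$. The operator $t\bd_t+tF$ acts on it. A rapid decay cycle can be represented by a closed semialgebraic chain on which $-\Re\,tF$ is proper and bounded below. By the \L ojasiewicz inequality, $e^{tF}$ decays on it faster than any power of the coordinates. So the integrals of $e^{tF}$ times a form of polynomial growth converge and satisfy Stokes' theorem.

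\subsection{Chains with small support}
We need chains on $L$ which ignore strata whose \emph{images} have small dimension. Let $\cS_m$ be the family of compact subsets of $L$ covered by countably many smooth images of manifolds of dimension at most $m$. Using Borel--Moore homology with complex coefficients, put
$$C_m=\varinjlim H_m(S,S'),\qquad S'\subset S,\quad S\in\cS_m,\quad S'\in\cS_{m-1}.$$
The boundary maps of triples make $C_*$ a complex, concentrated in degrees $0,\dots,n$. It receives a map from the complex $C^{PL}_*$ of piecewise linear chains.

\begin{lemma}\label{lem:chains}
The map $C_*^{PL}\to C_*$ is a quasi-isomorphism.
\end{lemma}

\begin{proof}
A set $S\in\cS_m$ has topological dimension at most $m$, so $H_k(S)=0$ for $k>m$. Enlarge $S$ by the $m$-skeleton of a smooth triangulation of $L\setminus S$. It stays in $\cS_m$, and its complement now retracts onto a complex of dimension at most $n-m-1$. By duality, $H_k(S)\to H_k(L)$ is bijective for $k<m$ and onto for $k=m$. Such sets are cofinal. The usual argument for cellular homology then identifies the homology of both complexes with $H_*(L)$.
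\end{proof}

We obtain chains as follows. Let $f\colon\overline P\to L$ be a continuous map from a compact space. Let $P\subset\overline P$ be an open subset which is an oriented topological $m$-manifold with boundary. Suppose that the images of $\overline P$, of $\overline P\setminus\operatorname{int}P$ and of $\overline P\setminus P$ lie in $\cS_m$, $\cS_{m-1}$ and $\cS_{m-2}$ respectively. Then the fundamental class defines a chain $[P]\in C_m$, and $\bd[P]=[\bd P]$. We call a subset of $\overline P$ \emph{negligible} if its image is covered by countably many smooth images of dimension at most $m-2$.

\subsection{The twisted complex}
For $v\in\Lambda$, let $\sigma_v\colon C_m\to C_{m+1}$ be the operation of sweeping by $(s,p)\mapsto p+sv$, $s\in\R/\Z$. It anticommutes with $\bd$. The composition $\sigma_v\sigma_w$ is sweeping by a multiple of a subtorus, and depends only on $v\wedge w$. Hence
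\begin{equation}\label{eq:sigma}
\sigma_v\sigma_w=-\sigma_w\sigma_v,\qquad \sigma_{v+w}\sigma_w=\sigma_v\sigma_w.
\end{equation}
For $F=\sum f_wx^w$, define an operator on $\cC=\C[\Lambda][t]\otimes C_*$ by
$$D_F=\bd+\sigma+t\sigma^F,\qquad \sigma(x^v\xi)=x^v\sigma_v\xi,\qquad \sigma^F(x^v\xi)=\sum_wf_w\,x^{v+w}\sigma_w\xi.$$
By \eqref{eq:sigma}, $D_F^2=0$. Call $\sum x^v\xi_v$ \emph{invariant} if each $\xi_v$ is represented by pairs $(S,S')$ invariant under translation by $\R v$. The invariant elements form a subcomplex on which $\sigma=0$.

\begin{lemma}\label{lem:twisted}
There is an isomorphism $I\colon H(\cC,D_F)\to\mathcal H(F)$, compatible with specialising $t$, and given on piecewise linear chains by integrating constant forms. If $\xi$ is an invariant cycle, then $(t\bd_t+tF)\xi$ is a cycle, and its image is $(t\bd_t+tF)I(\xi)$. On a product of two tori, $I$ takes the cross product of invariant cycles to the exterior product of their images.
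\end{lemma}

\begin{proof}
Integration is a quasi-isomorphism $C_*^{PL}\to\bigwedge^*\Lambda_\C$ taking $\sigma_v$ to $v\wedge$. So it takes $\sigma+t\sigma^F$ to $d+t\,dF\wedge$. The terms added to $\bd$ raise the degree, and degrees are bounded. By the perturbation lemma applied to mapping cones, both integration and the map of Lemma~\ref{lem:chains} remain quasi-isomorphisms after twisting. This defines $I$.

For $v\ne0$, an invariant chain is the product of a circle with a chain on the quotient torus; one recovers the latter by slicing at a generic level. So Lemma~\ref{lem:chains} also holds for invariant chains. Thus an invariant cycle can be written as $\xi=\xi'+D_F\eta$, with $\xi'$ piecewise linear and both $\xi'$ and $\eta$ invariant. For invariant $x^v\eta_v$, \eqref{eq:sigma} gives $\sigma_{v+w}\eta_v=\sigma_w\eta_v$. It follows that $D_F$ commutes with $t\bd_t+tF$ on invariant elements. Also, the Leibniz rule holds for cross products of invariant elements, as $\sigma$ vanishes on them. So in both assertions we may replace $\xi$ by $\xi'$, for which they are clear.
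\end{proof}

\subsection{The mean value of a loop}
For a loop $\ell\colon\R/\Z\to L$ in class $v$, with lift $\tilde\ell$ to $\Lambda_\R$, put
$$\mm(\ell)=\int_0^1\tilde\ell(s)\,ds\ \in L.$$
Rotating the parameter by $s$ adds $sv$ to $\mm$. For a map $u$ from the parametrised unit disk, $\mm(u)$ denotes the mean of its boundary.

Suppose a sequence of such maps Gromov converges to a main component $u_0$ with bubble trees. Let the trees on the boundary be attached at $s_i\in\R/\Z$, with boundary classes $v_i$. The lifted loops stay bounded, and converge almost everywhere to a lift of $\bd u_0$ with jumps $v_i$ at $s_i$. So the means converge to
\begin{equation}\label{eq:mean}
\mm(u_0)-\sum s_iv_i.
\end{equation}
This extends $\mm$ continuously to the Gromov compactification.

\subsection{Transversality}\label{sub:trans}
On disks and annuli we use tame almost complex structures which depend on the radial coordinate only. They are constant near the centre and near each boundary circle. Rotation then acts on all moduli spaces. Call a non-constant solution \emph{symmetric} if a non-trivial rotation fixes it.

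A non-constant, non-symmetric solution $u$ has a dense set of immersed points $z$ such that $u(z)$ is attained nowhere else on the circle through $z$. Otherwise, Baire's theorem gives a local diffeomorphism $\phi\ne\mathrm{id}$ which preserves each circle and satisfies $u\circ\phi=u$. It is holomorphic, hence a rotation, and $u$ is symmetric by unique continuation. The usual argument \cite{MS} now shows that, for generic data, these solutions are regular and their evaluation maps are transverse to given cycles and to spaces of simple bubbles. Constant solutions are regular too.

A symmetric solution covers a non-symmetric one for the induced data, and has the same mean up to a fixed translation. The Maslov index of the latter is smaller by at least $2$. So symmetric solutions are always negligible.

We use the standard compactness, gluing and orientation theorems for regular curves \cite{MS,FOOO,BC}. Reversing the sign convention for $n_B$ replaces $W$ by $-W$, and affects none of our theorems.

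\section{Proof}\label{sec:proof}

This section proves Theorem~\ref{th:ch}. In the quantum product $*$, a sphere class $S$ has weight $t^{c_1(S)}$.

\subsection{Disks}
Represent a class $\alpha\in H^*(X;\Z)$ by a generic pseudocycle. Consider the parametrised disks in class $A\in H_2(X,L)$ whose centre lies on $\alpha$. This space has dimension $m=n+\mu(A)-\deg\alpha$.

\begin{lemma}\label{lem:disks}
Under $\mm$, this space defines a chain $\cN_A(\alpha)\in C_m$. The sum
$$\cN(\alpha)=\sum_At^{\mu(A)/2}x^{\bd A}\,\cN_A(\alpha)$$
is an invariant $D_W$-cycle, whose class depends only on the cohomology class $\alpha$.
\end{lemma}

\begin{proof}
In a Gromov limit, forget all bubbles except a chain of spheres joining the centre to $\alpha$, if there is one. By \eqref{eq:mean}, a boundary tree of index $\mu_i$ adds at most one parameter to the image, while it lowers the index of the rest by $\mu_i\ge2$. A forgotten tree of spheres lowers the index by at least $2$ and adds nothing. A chain of spheres at the centre, after reduction to a simple chain, costs at least two dimensions by monotonicity. So does a symmetric main component.

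Everything is therefore negligible, except for a regular disk with a single disk bubble in a class $B$ of index $2$. Gluing makes these configurations the boundary of the moduli space. Forgetting the bubble, but not its position, has degree $n_B$, and $\mm$ factors through this map. Hence
\begin{equation}\label{eq:bdN}
\bd\cN_A(\alpha)=-\sum_Bn_B\,\sigma_{\bd B}\,\cN_{A-B}(\alpha).
\end{equation}
Rotation acts on the compactified space, so $\cN(\alpha)$ is invariant. Thus \eqref{eq:bdN} says that $D_W\cN(\alpha)=0$. The sum is finite by Gromov compactness, because $C_m=0$ for $m>n$. The same construction applied to a bordism of pseudocycles proves the last assertion.
\end{proof}

Put $\Phi^+(\alpha)=I(\cN(\alpha))\in\mathcal H(W)$, and extend it linearly over $\C[t]$.

Let $L'$ be the graph of $\varepsilon\,df$ in a Weinstein neighbourhood, where $f=\sum\cos2\pi q_i$ and $\varepsilon$ is small. We identify $L'$ with $L$ by projection; it has the same potential. Repeat the construction for $L'$, using $-\mm$ instead of $\mm$. This changes the sign of each $\sigma_v$, and gives $D_{-W}$-cycles $\cN'(\alpha)$ and classes $\Phi^-(\alpha)\in\mathcal H(-W)$.

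At $t=0$ only constant disks contribute, so
\begin{equation}\label{eq:zero}
\Phi^\pm(\alpha)|_{t=0}=\pm[\alpha\cap L]\in\textstyle\bigwedge^{n-\deg\alpha}\Lambda_\C,
\end{equation}
where the sign on the right is not specified. This has top degree only when $\deg\alpha=0$.

\subsection{The connection}

\begin{lemma}\label{lem:conn}
For even $\alpha$, one has $(t\bd_t\pm tW)\,\Phi^\pm(\alpha)=\pm\,\Phi^\pm(c_1*\alpha)$.
\end{lemma}

\begin{proof}
Since $L$ is oriented, $\mu/2$ comes from a class in $H^2(X,L;\Z)$ lifting $c_1$. Let $Z\subset X\setminus L$ be a generic closed submanifold dual to it. Consider pairs $(u,r)$, where $u$ is a disk as in Lemma~\ref{lem:disks}, $r\in(0,1)$ and $u(r)\in Z$. They form a space of dimension $m-1$, with three kinds of boundary.
\begin{enumerate}
\item A disk of index $2$ bubbles off while $r$ stays in $(0,1)$. This is treated as in \eqref{eq:bdN}.
\item As $r\to0$, a sphere carrying both constraints forms at the centre. It may be constant. These configurations make up $\cN(c_1*\alpha)$.
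\item As $r\to1$, a disk in a class $B$ of index $2$ forms at the point $1$ and carries the constraint $Z$. Forgetting it has degree $n_B(B\cdot Z)=n_B$, and does not change $\mm$. These configurations make up $tW\cN(\alpha)$.
\end{enumerate}
The count in Lemma~\ref{lem:disks} shows that the other limits are negligible, with one case to add. A sphere of Chern number one may form at $r\in(0,1]$ and carry the constraint $Z$. Then the main component has index $m-2$, and $u_0(r)$ lies in the codimension two set swept out by such spheres. So the image has dimension at most $m-3$.

Let $\cP\in\cC$ be the weighted sum of the resulting chains. Rotating a pair $(u,r)$ gives a disk with an arbitrary point, other than the centre, mapped to $Z$. Forgetting that point has degree $A\cdot Z=\mu(A)/2$. Altogether,
$$\sigma\cP=t\bd_t\cN(\alpha),\qquad \bd\cP=-t\sigma^W\cP+tW\cN(\alpha)-\cN(c_1*\alpha).$$
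The signs can be checked against \eqref{eq:bdN}. After rotation, boundaries (1) and (3) cover the boundary of $\cN_A(\alpha)$ with degrees $(A-B)\cdot Z$ and $B\cdot Z$, which add up to $A\cdot Z$. Boundaries (2) and (3) are opposite ends of the interval.

So $D_W\cP=(t\bd_t+tW)\cN(\alpha)-\cN(c_1*\alpha)$, and Lemma~\ref{lem:twisted} applies. Changing the sign of each $\sigma_v$ gives the statement for $\Phi^-$.
\end{proof}

\subsection{Annuli}
Put $F=W(x)-W(x')$ on $T\times T$, and set $t=1$. Consider the Floer operator of the pair $(L,L')$ with all local systems at once:
$$\delta=\sum_u\pm\,x^{d(u)}x'^{\,d'(u)}\cdot(p\mapsto q).$$
Here $u$ runs over rigid strips from $p$ to $q$, and $d(u),d'(u)\in\Lambda_\R$ are the displacements of its two boundary arcs, with the boundary orientation. The exponents are congruent to $q-p$ and $p-q$ modulo $\Lambda$. After choosing lifts of the points of $L\cap L'$ to $\Lambda_\R$, we regard $\delta$ as a matrix of Laurent polynomials. It acts on a trivial bundle with a flat connection $\nabla$, which is $d$ plus a diagonal matrix of constant logarithmic forms. The matrix $\nabla\delta$ is obtained by differentiating the monomials displayed above.

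We use two standard facts. First, $\delta^2=\epsilon F$ for a sign $\epsilon$ \cite{Oh}. Second, $\delta=\delta_0+\delta_1+\cdots$, where $\delta_k$ counts strips of area close to $k$ and has Morse degree $1-2k$. For a suitable choice of data near $L$, the operator $\delta_0$ is the Morse differential of $f$ \cite{Fl}. This is the Koszul differential of the functions $z_i=1-x_i/x_i'$.

Let $e_a$, $e^a$ be dual bases of $H^{\mathrm{ev}}(X;\Q)$.

\begin{lemma}\label{lem:cardy}
In the cohomology of $d+dF\wedge$ in degree $2n$,
$$\sum_a\Phi^+(e_a)\boxtimes\Phi^-(e^a)=\pm\frac1{(2n)!}\str(\nabla\delta)^{2n}.$$
\end{lemma}

\begin{proof}
Consider parametrised annuli $[0,1]\times\R/\lambda\Z\to X$, for $0<\lambda<\infty$, with boundary circles on $L$ and $L'$. For small $\lambda$ we use the data glued from the two disks, and for large $\lambda$ the data defining $\delta$. Annuli of index $\mu$ have area $\mu/2$ and form a space of dimension $\mu+1$. Map it to $L\times L'$ by the mean of the first boundary loop and minus the mean of the second. Weight it by $x^vx'^{\,v'}$, where $v,v'$ are the boundary classes. The two circles have opposite orientations, so rotation translates the image in the direction $(v,v')$. We will see that this defines a chain $\mathcal Q$, which is therefore invariant.

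For $\lambda$ in a compact interval, the proof of Lemma~\ref{lem:disks} applies to each boundary circle. It contributes $-\sigma^F\mathcal Q$ to $\bd\mathcal Q$.

As $\lambda\to0$, an annulus breaks into two parametrised disks with a common centre. Further bubbles are negligible. So this boundary consists of pairs of disks whose centres lie on the diagonal of $X\times X$. A bordism from the diagonal to its rational K\"unneth decomposition makes it $D_F$-homologous to a sum of products $\cN(\alpha)\times\cN'(\alpha')$. For odd $\alpha$, the class $\Phi^+(\alpha)$ has no component of degree $n$, by parity. By Lemma~\ref{lem:twisted}, this end gives the left side of the formula.

As $\lambda\to\infty$, an annulus breaks into a cyclic sequence of strips and bubbles. Rescale the circle to length one, and record the limiting positions $s_i\in\R/\Z$ of the non-constant pieces. The lifted boundary loops converge to step functions with jumps at the $s_i$. So, as in \eqref{eq:mean}, the image is an affine function of the $s_i$, determined by the homology classes of the pieces. Each piece has index at least $1$, and the indices add up to $\mu$. A limit is thus negligible unless it consists of $\mu$ rigid strips at distinct positions. Floer gluing gives a collar of these limits.

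Cut the circle at $s=0$. Each sequence $(u_1,\dots,u_\mu)$ of rigid strips from a point $p$ back to itself contributes the simplex $0<s_1<\dots<s_\mu<1$. The map on it has partial derivatives $-(d(u_i),d'(u_i))$. By the gluing rule for orientations, its sign is the product of the signs of the strips and the intersection sign at $p$, up to a sign depending only on $\mu$ and $n$. The simplex has volume $1/\mu!$, so integration turns these chains into $\pm\str(\nabla\delta)^\mu/\mu!$.

The two ends are $D_F$-homologous through $\mathcal Q$. Apply $I$ and take the part of degree $2n$.
\end{proof}

\subsection{The intersection number}

\begin{lemma}\label{lem:int}
For $\Gamma\in H^+$ and $\Gamma'\in H^-$,
$$\frac1{(2n)!}\int_{\Gamma\times\Gamma'}e^F\str(\nabla\delta)^{2n}=\pm(2\pi i)^n\,\Gamma\cdot\Gamma'.$$
\end{lemma}

\begin{proof}
We use Quillen's superconnections \cite{Qu}. Let $\delta_0^*$ be the adjoint of the Koszul differential, so that the supercommutator $[\delta_0,\delta_0^*]$ is $|z|^2$. For $s\ge0$ put
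$$\beta_s=\str\exp\bigl(\epsilon(\nabla+\delta-\epsilon s\delta_0^*)^2\bigr).$$
The integrand is the component of $\beta_0$ in degree $2n$, up to sign. The exponent is $F-s|z|^2$, plus terms which have positive form degree or lower the Morse degree. So $\beta_s$ is $e^{F-s|z|^2}$ times a form of polynomial growth. By the transgression formula, $\bd_s\beta_s$ has a primitive of the same kind. Hence the integral of $\beta_s$ does not depend on $s$.

Choose $\Gamma$ and $\Gamma'$ transverse. They meet in finitely many points, as their intersection is compact. Conjugation by $s^{\deg/2}$ turns the superconnection into
$$\nabla+\sqrt s\,(\delta_0-\epsilon\delta_0^*)+\sum_{k\ge1}s^{1/2-k}\delta_k.$$
Note that $[\delta_1,\delta_0^*]=O(|z|)$. So on compact sets the component of $\beta_s$ in degree $2n$ is
$$e^{F-s|z|^2}\Bigl(\pm s^n\prod_idz_i\wedge d\bar z_i+O(s^n|z|)+O(s^{n-1/2})\Bigr).$$
Since $F=0$ on the diagonal $z=0$, each intersection point contributes $\pm(2\pi i)^n$ times its sign as $s\to\infty$. Away from these points, $|z|^{-1}$ has polynomial growth on $\Gamma\times\Gamma'$ by the \L ojasiewicz inequality. There the integral tends to zero by dominated convergence.
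\end{proof}

\subsection{Concluding the proof}
Transport $\Gamma\in H^\pm$ to $H^\pm_t$, and define $s^\pm_\Gamma(t)\in H^{\mathrm{ev}}(X;\C)$ by
$$\int_Xs_\Gamma^\pm(t)\,\alpha=\int_\Gamma e^{\pm tW}\Phi^\pm(\alpha).$$
Lemma~\ref{lem:conn} gives
\begin{equation}\label{eq:qde}
t\bd_ts^\pm_\Gamma=\pm\,c_1*s^\pm_\Gamma.
\end{equation}
The residue at $t=0$ is nilpotent. So there are holomorphic matrices $S^\pm(t)$ with $S^\pm(0)=1$, and unique constant vectors $\ch^\pm(\Gamma)$, such that
$$s^\pm_\Gamma(t)=S^\pm(t)\,t^{\pm c_1}\,\ch^\pm(\Gamma).$$
Part (a) of Theorem~\ref{th:ch} is immediate.

By \eqref{eq:qde}, the pairing $\int_Xs^+_\Gamma s^-_{\Gamma'}$ is constant in $t$. Its limit as $t\to0$ is $\int_X\ch^+(\Gamma)\ch^-(\Gamma')$. Its value at $t=1$ is $\pm(2\pi i)^n\Gamma\cdot\Gamma'$, by Lemmas~\ref{lem:cardy} and~\ref{lem:int}. This is (b).

Finally, $s^\pm_{T_c}$ is entire in $t$, so $\ch^\pm(T_c)=s^\pm_{T_c}(0)$. Part (c) follows from \eqref{eq:zero}.\qed

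\section{B-fields and a criterion for completeness}\label{sec:var}

\subsection{The second cohomology}

\begin{proof}[Proof of Theorem~\ref{th:main}(ii)]
For $a\in H^2(X;\Z)$, equation \eqref{eq:bdN} in Maslov index $2$ shows that $v\wedge[a\cap L]=0$ for every exponent $v$ of $W$. The exponents span $\Lambda_\Q$, so $a|_L=0$. Thus a basis $a_1,\dots,a_r$ of $H^2(X;\Q)$ can be represented by submanifolds $Z_i$ disjoint from a neighbourhood of $L$ containing $L'$.

For $b\in(\C^*)^r$, give each curve $u$ the additional weight $\prod b_i^{u\cdot Z_i}$. This deforms the potential to $W_b$, and deforms the quantum product. The weights are multiplicative under gluing, so Section~\ref{sec:proof} is unchanged. For general $b$ the Newton polytope of $W_b$ contains that of $W$, so Section~\ref{sec:fibres} and Lemma~\ref{lem:lattice} apply too. The proof of Lemma~\ref{lem:conn}, with $Z_i$ in place of $Z$, gives
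$$b_i\bd_{b_i}s^+_\Gamma=a_i*s^+_\Gamma.$$

The family of fibres is locally trivial outside a hypersurface in the space of $(w,b)$. Choose a compact torus $\{|b_i|=\mathrm{const}_i\}$ avoiding the zeros of the leading coefficient, in $w$, of its equation. For $|w|$ large, the coordinate circles then give monodromies $M_1,\dots,M_r$ commuting with each other and with $M_0=M$. They preserve $\E$ when the base point is very general. Letting $t\to0$ in the last equation shows that the $i$th circle acts on $\ch^+$ by $e^{2\pi ia_i}$.

Put $a_0=c_1$. As in Section~\ref{sec:fibres}, the $M_i$ are unipotent on $\E$, and their logarithms satisfy
$$(N_iN_jy,y')=\pm\Bigl(\int_Xc_1a_ia_j\Bigr)(y,\gamma)(y',\gamma),$$
with one sign for all $i,j$. Each $N_i$ commutes with $N$. So it kills $\gamma$, and induces a nilpotent skew operator on $\gamma^\perp/\gamma$ which kills $h$. The orthogonal complement of $h$ there is definite, so this operator is zero. Hence $N_iy=(y,\gamma)h_i-(y,h_i)\gamma$ for vectors $h_i\in\gamma^\perp/\gamma$, with $h_0=h$. It follows that $(h_i,h_j)=\int_Xc_1a_ia_j$. The space $\gamma^\perp/\gamma$ has signature $(1,\rho-1)$ with $\rho\le19$, and $c_1^3>0$. The claim follows.
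\end{proof}

\subsection{Simple spectrum}

\begin{proof}[Proof of Proposition~\ref{prop:simple}]
Suppose $L$ is not complete. Then $T_c$ can be translated to infinity while $W$ stays bounded on it. The part of a rapid decay cycle on which $W$ is bounded is compact. So $T_c$ pairs trivially with both $H^+$ and $H^-$.

Let $\mathcal K\subset H^{\mathrm{ev}}(X)\otimes\C(t)$ be the kernel of the top degree part of $\Phi^+$. By Lemma~\ref{lem:conn} it is preserved by $t\bd_t+c_1*$. By definition, $s^+_{T_c}$ is orthogonal to $\mathcal K$. On the other hand, $s^-_{T_c}$ is orthogonal to every $s^+_\Gamma$, by Theorem~\ref{th:ch}(b). Periods give a perfect pairing between twisted de Rham cohomology and rapid decay homology \cite{Hi}. So $s^-_{T_c}$ takes values in $\mathcal K$.

Let $\mathcal A^\pm$ be the smallest subconnection over $\C(t)$ containing the solution $s^\pm_{T_c}$ of \eqref{eq:qde}. We have shown that $\mathcal A^+$ and $\mathcal A^-$ are orthogonal. The substitution $t\mapsto-t$, combined with $(-1)^{\deg/2}$, exchanges the two equations \eqref{eq:qde}. It exchanges $\mathcal A^+$ and $\mathcal A^-$, because the solutions $s^\pm_{T_c}$ are determined by their values at $t=0$.

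Since the spectrum is simple, each connection splits formally at $t=\infty$ into pairwise non-isomorphic summands of rank one, labelled by the eigenvalues. Two summands for opposite signs pair non-trivially exactly when their labels agree. Formally, $\mathcal A^+$ and $\mathcal A^-$ are sums of summands with the same non-empty set of labels. So they are not orthogonal, a contradiction.
\end{proof}

\end{document}
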